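\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\scal}{\mathrm{scal}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Stochastic completeness and scalar curvature]{Stochastic completeness and scalar curvature\\ of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Yau, Brownian motion on a geodesically complete Riemannian manifold does not explode if the Ricci curvature is bounded from below.
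We show that on a K\"ahler manifold a lower bound for the scalar curvature is enough.
Nothing is assumed about the K\"ahler class, the topology or the complex structure at infinity, and the volume may grow doubly exponentially.
The proof rests on an upper bound for the Ricci form which holds on every complete K\"ahler manifold.
\end{abstract}

\maketitle

\section{Introduction}

Consider a connected Riemannian manifold $M$ which is complete, by which we always mean geodesically complete.
Write $\Delta$ for its Laplace-Beltrami operator and $p(t,x,y)$ for the integral kernel of $e^{t\Delta}$.
The number $\int_M p(t,x,y)\,dy\le 1$ is the probability that a Brownian path started at $x$ has not escaped to infinity by time $t$.

\begin{dfn}
The manifold $M$ is \emph{stochastically complete} if this probability equals $1$ for all $t>0$ and $x\in M$.
\end{dfn}

Equivalently, $\Delta v=v$ has no bounded positive solution \cite[Thm.~6.2]{G}.
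By \cite{PRS} it is also equivalent to the \emph{weak Omori-Yau maximum principle}: every $u\in C^2(M)$ which is bounded from above has a maximizing sequence $x_k$ with $\limsup\Delta u(x_k)\le0$.

There are two classical sufficient conditions.
The first one, due to Yau \cite{Y}, is a lower bound for the Ricci curvature.
The second one, due to Grigor'yan \cite[Thm.~9.1]{G}, is
\begin{equation}\label{eq:Grig}
\int^\infty\frac{r\,dr}{\log V(x,r)}=\infty ,
\end{equation}
where $V(x,r)$ is the volume of the ball $B(x,r)$.
It contains the first by volume comparison.
B\"ar and Bessa \cite{BB} showed that the natural refinement of \eqref{eq:Grig} suggested by spherically symmetric manifolds is neither sufficient nor necessary.

One may instead try to weaken the curvature assumption.
In general, scalar curvature gives no information.

\begin{example}\label{ex:herm}
Equip $\R\times S^1\times S^2$ with the complete metric $dr^2+e^{2r^4}d\theta^2+e^{-2r^2}g_{S^2}$.
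Its scalar curvature is $2e^{2r^2}$ plus a polynomial in $r$, so it tends to $+\infty$.
Let $u<1$ be an increasing function of $r$ with $u=1-1/r$ for $r\ge1$.
Then $\Delta u=4r-4r^{-1}-2r^{-3}$ for $r\geq 1$, and the manifold is stochastically incomplete.
Note that the metric is Hermitian for the product complex structure.
\end{example}

Our main result is that this cannot happen for a K\"ahler metric.

\begin{thm}\label{thm:main}
Every complete K\"ahler manifold whose scalar curvature is bounded from below is stochastically complete.
\end{thm}

Such manifolds can violate \eqref{eq:Grig} by a wide margin, see Remark~\ref{rem:growth}.
The K\"ahler class need not be rational and no pseudoconvexity is assumed.
Hence there are in general no positive line bundles, no holomorphic functions and no exhaustions with controlled complex Hessian to work with.
They are replaced by the following theorem, which has no curvature hypothesis.

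Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalize the K\"ahler form $\omega$ so that the Euclidean metric corresponds to $dd^c|z|^2$.
Let $\ric=-dd^c\log\det(g_{j\bar k})$ be the Ricci form.

\begin{thm}\label{thm:ric}
Let $M$ be a complete connected K\"ahler manifold of complex dimension $n$.
Suppose that $\omega\ge dd^c|z|^2$ on a closed unit coordinate ball centered at $o\in M$.
Then there is a quasi-plurisubharmonic function $\psi$ on $M$ with $\psi(o)>-\infty$ and
\begin{equation}\label{eq:ric}
\ric\;\le\;(n+1)\,\omega+dd^c\psi .
\end{equation}
\end{thm}

The hypothesis can always be achieved by multiplying the metric by a large constant.
For ample line bundles on projective manifolds, inequalities of this type are obtained from Wronskians of sections, see e.g.\ \cite{E}.
Our $\psi$ is a substitute for the logarithm of such a Wronskian.
It is built in Sections~\ref{sec:energy} and~\ref{sec:ric} from the Monge-Amp\`ere energy, whose theory on compact manifolds \cite{BBGZ} serves as a model.

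In Section~\ref{sec:ineq} we combine \eqref{eq:ric} with the scalar curvature bound to control the Ricci term in Bochner's formula.
Here \eqref{eq:ric} plays the role which the Gauss-Bonnet theorem has in the work of Stern \cite{S} and of Munteanu and Wang \cite{MW} on $3$-manifolds.
In Section~\ref{sec:bound} we show that $\psi$ is bounded from above, by adapting Colding's monotonicity formula for the Green function \cite{C}.
Theorem~\ref{thm:main} is then proved in Section~\ref{sec:proof}.

\section{The Monge-Amp\`ere energy}\label{sec:energy}

From now on $M$ is a complete connected K\"ahler manifold of complex dimension $n$.
Functions are integrated against $\omega^n$.
This is a constant multiple of the Riemannian measure which gives the Euclidean unit ball mass $1$.
We write $\omega_\phi=\omega+dd^c\phi$ and $\Box=\frac14\Delta$, so that $n\,dd^c\phi\wedge\omega^{n-1}=\Box\phi\;\omega^n$.
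By completeness there are compactly supported cut-off functions $\chi_R\to1$ with $|\nabla\chi_R|\le1/R$.

We use the Bedford-Taylor theory of bounded plurisubharmonic (psh) functions freely \cite{BT,GZ}.
For a bounded upper semicontinuous function $h$ let $P(h)$ be the largest $\omega$-psh function below $h$.
We recall two facts, both of a local nature.
\begin{itemize}
\item[(F1)]
On any open set where $h$ is quasi-continuous, $\omega_{P(h)}^n$ is carried by $\{P(h)=h\}$.
This also holds if $\omega$ is only Hermitian \cite[Thm.~2.3]{GL}.
\item[(F2)]
If $\phi$ is bounded and $\omega$-psh and $\omega_\phi^n\ge m\,\omega^n$ for a function $m\geq0$, then $\omega_\phi\wedge\omega^{n-1}\ge m^{1/n}\omega^n$, that is, $\Box\phi\ge n(m^{1/n}-1)$ \cite{D}.
\end{itemize}

We say that a bounded $\omega$-psh function $b\le0$ has \emph{finite energy} if $\int|b|\,\omega_b^j\wedge\omega^{n-j}<\infty$ for $0\le j\le n$.
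The conformal change in the next proof is borrowed from the theory of the Chern-Ricci flow \cite{LT}.

\begin{lemma}\label{lem:envelope}
If $\vartheta\in C_c^\infty(M)$ and $\vartheta\le0$, then $P(\vartheta)$ has finite energy.
\end{lemma}

\begin{proof}
We may assume that $M$ is non-compact.
Put $A=\sup|\vartheta|$ and let $\eps>0$ be small.
Choose a smooth domain $\Omega\Subset M$ and a smooth function $\delta:\Omega\to(0,1]$ with $|\nabla\delta|\le\eps$ which tends to $0$ at $\partial\Omega$ and equals $1$ near the support of $\vartheta$.
By completeness we can have $\delta=1$ on any given compact set.
Put $\tilde\omega=\delta^{-2}\omega$ and let $v\ge-A$ be the largest $\tilde\omega$-psh function on $\Omega$ below $\vartheta$.

Let $s$ be the distance to $\partial\Omega$, so that $\tilde\omega\ge(\eps s)^{-2}\omega$.
Let $\eta:\R\to[0,1]$ be smooth with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$.
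The complex Hessian of $-A\,\eta(-T^{-1}\log s)$ is $O(T^{-1}s^{-2})$.
For large $T$ this function is therefore $\tilde\omega$-psh and lies below $\vartheta$.
Hence $v$ has compact support in $\Omega$.

Put $\Theta_j=\tilde\omega_v^j\wedge\tilde\omega^{n-1-j}$ and
$$
I_j=\int|v|\,\tilde\omega_v^j\wedge\tilde\omega^{n-j},\qquad D_j=\int dv\wedge d^cv\wedge\Theta_j .
$$
We have $d\Theta_j=-2\,d\log\delta\wedge(j\Theta_{j-1}+(n-1-j)\Theta_j)$ and $d\log\delta\wedge d^c\log\delta\le\eps^2\tilde\omega$.
Stokes' theorem and the Cauchy-Schwarz inequality give
$$
I_j+D_j\le I_{j+1}+C(n)\,\eps\sqrt A\,\sum_{i<n}(I_i+D_i),\qquad j<n .
$$
If $\eps$ is small in terms of $n$ and $A$, it follows that $I_j\le2nI_n$ for all $j$.
By (F1), $I_n=\int|\vartheta|\,\omega_v^n$.
This is bounded independently of $\Omega$ and $\delta$ by the Chern-Levine-Nirenberg inequality.

Now take an exhausting sequence $(\Omega_k,\delta_k)$ with $\delta_{k+1}=1$ on $\Omega_k$.
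The corresponding functions $v_k$ decrease to $P(\vartheta)$ and the bounds pass to the limit.
\end{proof}

Denote by $[b,0]$ the set of $\omega$-psh functions $\phi$ with $b\le\phi\le0$.

\begin{lemma}\label{lem:tight}
Let $b$ have finite energy.
Let $\phi,\phi_1,\dots,\phi_{n-1}$ range over $[b,0]$ and put $\Theta=\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_{n-1}}$.
Then the measures $|b|\,\omega_\phi\wedge\Theta$ have bounded mass and are uniformly tight, and $\int d\phi\wedge d^c\phi\wedge\Theta<\infty$.
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(M)$ put
$$
m(\phi)=\int\chi^2|b|\,\omega_\phi\wedge\Theta,\qquad D(\phi)=\int\chi^2d\phi\wedge d^c\phi\wedge\Theta ,
$$
and $N=\int(\chi^2+|\nabla\chi|^2)|b|\,(\omega+\omega_b)\wedge\Theta$.
Constants may depend on $\sup|b|$.
Integration by parts gives $D(\phi)\le m(\phi)+C\sqrt{ND(\phi)}$.
Thus $D(\phi)\le C(m(\phi)+N)$, and in particular $D(b)\le CN$.
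A second integration by parts gives $m(\phi)\le N+C(\sqrt{D(b)}+\sqrt N)\sqrt{D(\phi)}$.
Hence $m(\phi)+D(\phi)\le CN$.

Applying this to each of the $n$ factors in turn, we see that the mass of $|b|\,\omega_\phi\wedge\Theta$ on any Borel set is at most a constant times the mass of $|b|\,(\omega+\omega_b)^n$ on its $n$-neighborhood.
All assertions follow.
\end{proof}

Let $\EE$ be the union of the sets $[P(\vartheta),0]$ with $\vartheta$ as in Lemma~\ref{lem:envelope}.
The \emph{Monge-Amp\`ere energy}
$$
E(\phi)=\frac1{n+1}\sum_{j=0}^n\int\phi\;\omega_\phi^j\wedge\omega^{n-j}
$$
is finite on $\EE$.
By Lemma~\ref{lem:tight} the error terms produced by $\chi_R$ tend to $0$, so we may integrate by parts in $\EE$ as on a compact manifold.
The usual computation \cite{BBGZ} gives
\begin{equation}\label{eq:concave}
E(\phi')-E(\phi)=\frac1{n+1}\sum_{j=0}^n\int(\phi'-\phi)\,\omega_{\phi'}^j\wedge\omega_\phi^{n-j}\le\int(\phi'-\phi)\,\omega_\phi^n .
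\end{equation}
In particular, $E$ is increasing.
By tightness it is continuous along monotone sequences in $[b,0]$.
Hence it is upper semicontinuous on $[b,0]$ for the $L^1_{\rm loc}$-topology.

For a finite positive measure $\mu$ with compact support put
$$
\Psi(\mu)=\inf_{\phi\in\EE}\Big(\int\phi\,d\mu-E(\phi)\Big)\;\le\;0 .
$$
Clearly $\Psi$ decreases when $\mu$ increases.
The next two lemmas describe how $\Psi$ changes when $\mu$ is moved holomorphically and when it is spread out by diffusion.

\begin{lemma}\label{lem:psh}
Let $\iota_\zeta$ be a holomorphic family of embeddings of a closed ball of $\C^n$ into an open set on which $\omega=dd^c\rho$.
Let $\sigma_\zeta$ be the image of normalized Lebesgue measure.
Then $\Psi(\sigma_\zeta)+\int\rho\,d\sigma_\zeta$ is psh in $\zeta$ or identically $-\infty$.
\end{lemma}

\begin{proof}
Our function is the infimum of the continuous functions
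$$
F_\phi(\zeta)=\int(\phi+\rho)\,d\sigma_\zeta-E(\phi) ,
$$
so it is upper semicontinuous.
We check the mean value inequality on the unit disk $D\subset\C$.
Let $q$ be a continuous function on $\partial D$ which is strictly larger than this infimum.
Divide $\partial D$ into finitely many arcs $\Gamma_i$ such that $F_{\phi_i}<q$ on $\Gamma_i$ for some $\phi_i\in\EE$.
Choose $b=P(\vartheta)\ge-A$ below all $\phi_i$ and let $h_i$ be the harmonic measure of $\Gamma_i$.
Let $\Phi$ be the largest $\omega$-psh function on $D\times M$ below $\sum h_i(\zeta)\phi_i(x)$.
Then $\Phi_\zeta=\Phi(\zeta,\cdot)$ satisfies
\begin{equation}\label{eq:sandwich}
\max\big(b,\;\phi_i-A(1-h_i(\zeta))\big)\le\Phi_\zeta\le\sum\nolimits_kh_k(\zeta)\phi_k .
\end{equation}
By the maximum principle in $\zeta$, an $\omega$-psh function which agrees with $\Phi$ outside a small ball satisfies the same upper bound.
Hence $\omega_\Phi^{n+1}=0$.

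We claim that $E(\Phi_\zeta)$ is harmonic as a distribution.
Put $\Theta_j=\omega_\Phi^j\wedge\omega^{n-j}$ and $\mu_j=\omega_\Phi^j\wedge\omega^{n+1-j}$, so that $\mu_0=\mu_{n+1}=0$.
Given $D'\Subset D$, choose a smooth function $\theta\le0$ on $\bar D$ with $\theta=0$ on $D'$ and $\theta<-A$ near $\partial D$.
Then $\max(\Phi+\theta,b)$ extends by $b$ to $\C\mathbb P^1\times M$, and it is psh with respect to $\omega$ plus a large multiple of the Fubini-Study form.
Lemma~\ref{lem:tight} on this product shows that $d\Phi\wedge d^c\Phi\wedge\Theta_j$ and $|\Phi|\,dd^c|\zeta|^2\wedge\Theta_j$ have finite mass on $D'\times M$.

For $\eta\in C_c^\infty(D)$ we have
$$
\int\eta\chi_R\,(\mu_{j+1}-\mu_j)=\int\big(\chi_R\Phi\,dd^c\eta+d\chi_R\wedge(\Phi\,d^c\eta-\eta\,d^c\Phi)\big)\wedge\Theta_j ,
$$
and $d\chi_R\wedge d^c\chi_R\wedge\Theta_j\le R^{-2}\mu_j$.
Let $R\to\infty$.
By induction on $j$, each $\mu_j$ has finite mass over compact subsets of $D$, and $\int\eta\,(\mu_{j+1}-\mu_j)=\int\Phi\,dd^c\eta\wedge\Theta_j$.
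Summation over $j$ gives $\int_DE(\Phi_\zeta)\,dd^c\eta=0$, as claimed.

The function $E(\Phi_\zeta)$ is bounded and upper semicontinuous.
By \eqref{eq:sandwich} its lower limit at interior points of $\Gamma_i$ is at least $E(\phi_i)$.
Therefore $E(\Phi_0)\ge\sum h_i(0)E(\phi_i)$.
On the other hand, $\int(\Phi_\zeta+\rho)\,d\sigma_\zeta$ is bounded and subharmonic.
Its upper limit at an interior point $\zeta'$ of $\Gamma_i$ is at most $\int(\phi_i+\rho)\,d\sigma_{\zeta'}$.
Thus $F_{\Phi_0}(0)$ is at most the mean value of $q$.
\end{proof}

\begin{lemma}\label{lem:diffuse}
Let $M$ have infinite volume.
Let $m,m'\ge0$ be bounded functions with compact support such that $m'-m=\Box G$ for a compactly supported $C^{1,1}$-function $G\ge0$.
Then
$$
\Psi(m'\omega^n)\;\ge\;\Psi(m\,\omega^n)+n\int G\,\big((m')^{1/n}-1\big).
$$
\end{lemma}

\begin{proof}
Consider $F_A(\phi)=\int\max(\phi,-A)\,m'-E(\phi)$.
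Its infimum over $\EE$ tends to $\Psi(m'\omega^n)$ as $A\to\infty$.
Let $b=P(\vartheta)$ where $\vartheta\ge-A$ with equality on the support $S$ of $m'$.
Replacing $\phi$ by $\max(\phi,b)$ does not increase $F_A$.
Hence $F_A$ has a minimizer $\phi_A\in[b,0]$.

For $0\le\eta\in C_c^\infty(M)$ and $t>0$ put $\phi^t=P(\phi_A-t\eta)\in\EE$.
By \eqref{eq:concave} and (F1),
$$
0\le F_A(\phi^t)-F_A(\phi_A)\le-\int\min(t\eta,\phi_A+A)\,m'+t\int\eta\;\omega_{\phi^t}^n .
$$
Since $\phi^t\to\phi_A$ uniformly as $t\to0$, we get $\omega_{\phi_A}^n\ge1_{\{\phi_A>-A\}}m'\omega^n$.
Now (F2) yields
$$
F_A(\phi_A)\ge\Psi(m\,\omega^n)+\int\phi_A\Box G\ge\Psi(m\,\omega^n)+n\int G\,\big(1_{\{\phi_A>-A\}}(m')^{1/n}-1\big).
$$
It remains to see that the volume of $S\cap\{\phi_A=-A\}$ tends to $0$.
Since $F_A(\phi_A)\le0$, we have
$$
\|\phi_A\|_{L^1}+\|\nabla\phi_A\|_{L^2}^2\le C|E(\phi_A)|\le C'\|\phi_A\|_{L^1(S)} .
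$$
The Poincar\'e inequality on a domain of very large volume containing $S$ gives $\|\phi_A\|_{L^1(S)}\le\frac1{2C'}\|\phi_A\|_{L^1}+C''\|\nabla\phi_A\|_{L^2}$.
Hence $\|\phi_A\|_{L^1}$ is bounded independently of $A$.
\end{proof}

\section{An upper bound for the Ricci form}\label{sec:ric}

We now prove Theorem~\ref{thm:ric}.
For a germ of a biholomorphism $\iota:(\C^n,0)\to(M,y)$ let $\sigma_{\iota,r}$ be the image of normalized Lebesgue measure on $\{|z|\le r\}$.
We will show that the function
\begin{equation}\label{eq:psi}
\psi(y)=\lim_{r\to0}\big((n+1)\Psi(\sigma_{\iota,r})-n\log r^2\big),\qquad\iota'(0)\text{ an isometry},
\end{equation}
is well defined and has the required properties.
Work in a chart in which $\omega=dd^c\rho$ and put, for an arbitrary germ $\iota$,
$$
F(\iota,r)=(n+1)\Big(\Psi(\sigma_{\iota,r})+\int\rho\,d\sigma_{\iota,r}\Big)-n\log r^2 .
$$
We first claim that
\begin{equation}\label{eq:upper}
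\limsup_{r\to0}F(\iota,r)\le\log|\det\iota'(0)|^2+C ,
\end{equation}
where $C$ depends only on $y$ and the chart.

After a translation and a dilation, $y=0$ and the chart contains the ball of radius $2\sqrt n$.
Let $a_1,\dots,a_n$ be the singular values of $\iota'(0)$.
After a unitary change of coordinates, $\sigma_{\iota,r}$ is for small $r$ carried by the open polydisk $U$ with radii $2ra_i$.
Put $L_i=-\log(2ra_i)^2$ and $L=(L_1\cdots L_n)^{1/n}$.
The relative extremal function of $\bar U$ in the unit polydisk is $\max(-1,\max_iL_i^{-1}\log|z_i|^2)$.
Hence $\bar U$ has Bedford-Taylor capacity $L^{-n}$.
So the function $b_t=P(-t1_U)\in\EE$, which takes values in $[-t,0]$, satisfies $\omega_{b_t}^n(\bar U)\le(t+C)^nL^{-n}$.

For $s>0$ we have $0\le b_t-b_{t+s}\le s$.
Thus \eqref{eq:concave} and (F1) give $E(b_t)-E(b_{t+s})\le s\,\omega_{b_{t+s}}^n(\bar U)$.
Integrating in $t$ we find
$$
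\Psi(\sigma_{\iota,r})\le-t-E(b_t)\le-t+\frac{(t+C)^{n+1}}{(n+1)L^n} .
$$
The choice $t=L-C$ yields $\Psi(\sigma_{\iota,r})\le-\frac n{n+1}L+C$.
Since $nL=\sum L_i+o(1)$ as $r\to0$, this proves \eqref{eq:upper}.

By Lemma~\ref{lem:psh}, applied to the family $z\mapsto\iota(\zeta z)$, the function $F(\iota,r)$ is convex in $\log r$.
By \eqref{eq:upper} it decreases to a limit $F(\iota)\in[-\infty,\infty)$ as $r\downarrow0$.
Again by Lemma~\ref{lem:psh}, $F$ is psh or identically $-\infty$ along every holomorphic family of germs.

Consider a family parametrized by $\C$ along which $\iota(0)$ and $\det\iota'(0)$ are constant.
Then $F$ is constant along it by \eqref{eq:upper} and Liouville's theorem.
We apply this to the family obtained by multiplying the nonlinear part of $\iota$ by $\zeta$, and to the families $z\mapsto\iota(e^{\zeta X}z)$ with $\operatorname{tr}X=0$.
Moreover, replacing $\iota(z)$ by $\iota(\zeta z)$ adds $n\log|\zeta|^2$ to $F$.
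It follows that
$$
F(\iota)=\log|\det\iota'(0)|^2+\tilde\psi(\iota(0)),
$$
where $\tilde\psi$ is psh or identically $-\infty$.
Hence the limit \eqref{eq:psi} exists, is independent of $\iota$, and equals $\tilde\psi-(n+1)\rho-\log\det(g_{j\bar k})$.
Since $M$ is connected, \eqref{eq:ric} follows once we know that $\psi(o)>-\infty$.

Let $\iota$ be the given coordinate ball at $o$.
Define $\phi_r\in C^{1,1}(M)$ by $\phi_r=0$ outside this ball and
$$
\phi_r+|z|^2=\begin{cases}\log|z|^2+1,&r\le|z|\le1,\\ \log r^2+|z|^2/r^2,&|z|\le r.\end{cases}
$$
Since $\omega\ge dd^c|z|^2$, we have $\phi_r\in\EE$ and $\omega_{\phi_r}^n\ge\sigma_{\iota,r}$.
The measures $\omega_{\phi_r}^n-\sigma_{\iota,r}$ and $\omega_{\phi_r}^j\wedge\omega^{n-j}$, $j<n$, have densities $O(|z|^{2-2n})$ on the ball, uniformly in $r$.
Using \eqref{eq:concave} we obtain
$$
\Psi(\sigma_{\iota,r})\ge\inf_{\phi\in\EE}\Big(\int\phi\;\omega_{\phi_r}^n-E(\phi)\Big)=\int\phi_r\,\omega_{\phi_r}^n-E(\phi_r)=\frac n{n+1}\log r^2+O(1).
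$$
Thus $\psi(o)>-\infty$ and Theorem~\ref{thm:ric} is proved.

\section{The Ricci term in Bochner's formula}\label{sec:ineq}

In this section we assume \eqref{eq:ric} and $\scal\ge-1$.
From here to the end of Section~\ref{sec:proof}, $C$ denotes constants depending only on $n$.
For a symmetric tensor $H$ let $H^J$ be its part invariant under the complex structure $J$.
Then \eqref{eq:ric} reads
$$
\Ric\le2(n+1)g+(\nabla^2\psi)^J .
$$
In particular, $\Delta\psi\ge-C$.
Locally, $\psi$ is a decreasing limit of smooth solutions of \eqref{eq:ric}, and these converge in $W^{1,q}$ for $q<2$.
This justifies the chain rule inequalities used below.

Let $h\ge\psi$ be a locally Lipschitz function on an open set $U\subset M$, and let $0<a\le\frac12$.
Put
$$
w=h-\psi\ge0,\qquad\ell=\log(1+w),\qquad\gamma=(1+w)^{-a}.
$$

\begin{lemma}\label{lem:ricci}
Let $u\in W^{2,q}_{\rm loc}(U)$ for all $q<\infty$ and let $\chi\geq0$ be Lipschitz with compact support in $U$.
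Then
\begin{align*}
-\int\chi^2\gamma\,\Ric(\nabla u,\nabla u)\le{}&\int\chi^2w\,(\Delta u)^2+C\int\chi^2\gamma\,|\nabla h||\nabla u||\nabla^2u|\\
&+C\int\Big(\chi^2\gamma\,(1+|\nabla h|^2)+\frac{1+w}a|\nabla\chi|^2\Big)|\nabla u|^2 .
\end{align*}
\end{lemma}

\begin{proof}
The tensor $T=|\nabla u|^2g-\nabla u\otimes\nabla u-J\nabla u\otimes J\nabla u$ is nonnegative and $J$-invariant.
We have $\langle T,\Ric\rangle=\scal\,|\nabla u|^2-2\Ric(\nabla u,\nabla u)$, and therefore
$$
-2\Ric(\nabla u,\nabla u)\le C|\nabla u|^2+\langle T,\nabla^2\psi\rangle .
$$
Put $H=(\nabla^2u)^J$.
Since $J$ is parallel and $dd^cu$ is closed, we have $2\div H=\nabla\Delta u$ and
$$
Z:=\div T=2H(\nabla u)-\Delta u\,\nabla u,\qquad\div Z=2|H|^2-(\Delta u)^2 .
$$
Multiplication by $\chi^2\gamma$ and integration by parts give
$$
-2\int\chi^2\gamma\,\Ric(\nabla u,\nabla u)\le\int\Big(C\chi^2\gamma|\nabla u|^2-\chi^2\gamma\langle Z,\nabla\psi\rangle-T\big(\nabla\psi,\nabla(\chi^2\gamma)\big)\Big).
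$$
For singular $\psi$ this follows by a partition of unity and local approximation.
Indeed, the only term quadratic in $\nabla w$ is nonpositive, so Fatou's lemma applies to it.

Now insert $\nabla\psi=\nabla h-\nabla w$.
The last term becomes
$$
\gamma\,T\Big(\nabla w-\nabla h,\;2\chi\nabla\chi-\frac{a\chi^2}{1+w}\nabla w\Big)\le C\Big(\chi^2\gamma|\nabla h|^2+\frac{1+w}a|\nabla\chi|^2\Big)|\nabla u|^2 .
$$
The term containing $\langle Z,\nabla h\rangle$ is of the required form.
Finally, write $\gamma\nabla w=\nabla\Gamma$ with $\Gamma=\int_0^w(1+s)^{-a}ds\in[0,w]$.
Then
\begin{align*}
\int\chi^2\langle Z,\nabla\Gamma\rangle&=\int\Gamma\,\big(\chi^2(\Delta u)^2-2\chi^2|H|^2-2\chi\langle Z,\nabla\chi\rangle\big)\\
&\le\int w\,\big(2\chi^2(\Delta u)^2+3|\nabla\chi|^2|\nabla u|^2\big).\qedhere
\end{align*}
\end{proof}

Derivatives of the weight $\gamma$ will be absorbed by a Hardy inequality.
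Suppose that $\Delta h\le\div Y$ for a vector field $Y$ with $|Y|\le1$.
Then $\Delta w\le\div Y+C$ and hence
\begin{equation}\label{eq:ell}
\Delta\ell+\tfrac12|\nabla\ell|^2\le\div\frac Y{1+w}+C .
\end{equation}
Testing with $\eta^2$ gives $\int|\nabla\ell|^2\eta^2\le C\int(|\nabla\eta|^2+\eta^2)$ for all compactly supported $\eta\in W^{1,2}(U)$.
We replace $\eta$ by $\sqrt\gamma\,\eta$ and obtain, if $a$ is small in terms of $n$,
\begin{equation}\label{eq:hardy}
\int\gamma\,|\nabla\ell|^2\eta^2\le C\int\gamma\,(|\nabla\eta|^2+\eta^2).
\end{equation}

\section{The potential is bounded from above}\label{sec:bound}

Neither the hypothesis nor the conclusion of Theorem~\ref{thm:main} changes if we replace $M$ by $M\times\C^{200}$ or multiply the metric by a constant.
So in this section and the next we assume that $n\ge200$, that $M$ has infinite volume, that $\scal\ge-1$, and that the hypothesis of Theorem~\ref{thm:ric} holds.
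Let $\psi$ be the function \eqref{eq:psi}.

\begin{prop}\label{prop:cone}
Let $\lambda\ge1$ and $\psi(x)>-\infty$.
If $\psi\le\psi(x)+\lambda\,d(x,\cdot)$ on $B(x,3/\lambda)$, then $\psi(x)\le2n\log\lambda+C$.
\end{prop}

Before proving this we draw the conclusion that
\begin{equation}\label{eq:bounded}
\sup\nolimits_M\psi\le C .
\end{equation}
The function $\Xi=e^{-\psi/4n}$ is positive and lower semicontinuous.
Given $y$ with $\psi(y)\ge0$, let $x$ be a minimum point of $\Xi+d(y,\cdot)$.
It exists by completeness.
Then $\psi(x)\ge\psi(y)$ and $\Xi\ge\Xi(x)-d(x,\cdot)$.
So the proposition applies with $\lambda=8n/\Xi(x)$.
It gives $\psi(x)\le\frac12\psi(x)+C$, and \eqref{eq:bounded} follows.

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
We spread out a small ball about $x$ along the level sets of a modified Green function and apply Lemma~\ref{lem:diffuse}.
The point is to show that $\Psi$ increases at least as much as it would in Euclidean space, up to a bounded error.

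In Steps 1--4 we use the metric $\lambda^2g$, for which the assumptions of Section~\ref{sec:ineq} remain valid.
Put $r=d(x,\cdot)$.
On $B(x,3)$ we take $h=\psi(x)+r$ and $Y=\nabla r$.

\smallskip
\emph{Step 1. A modified Green function.}
Put $K=32n$ and, for $t>0$,
$$
\xi(t)=\log(1+t^{-2}),\qquad s_1=-\frac{t\xi'}\xi\in(0,2],\qquad s_2=\frac{t(t\xi')'}\xi\in(0,4],
$$
$$
\beta(t)=\sqrt{\xi(t)\,t^{-n}},\qquad U(t)=\int_t^\infty\beta(s)\,ds .
$$
Fix a smooth domain $\Omega$ with $B(x,2)\Subset\Omega\Subset B(x,3)$.
We look for a function $f>0$ on $\Omega\setminus\{x\}$ with $f/r^2\to1$ at $x$ and $f\to\infty$ at $\partial\Omega$ such that
\begin{equation}\label{eq:f}
\Box f=nQ-\kappa,\qquad Q=\frac{|\nabla f|^2}{4f},\qquad\kappa=\kappa_0+\kappa_1,
\end{equation}
where
$$
\kappa_0=(\sqrt f-Q)_+,\qquad\kappa_1=\frac{n-s_1}2\,(Q-K)_+ .
$$
Here and below $\xi,s_1,s_2,\beta$ are evaluated at $f$.
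Where $\kappa=0$, the equation says that $f^{1-n}$ is harmonic.
For $u=U(f)$ it reads
\begin{equation}\label{eq:u}
\Delta u=-\beta\,\big(2(n-s_1)\min(Q,K)-4\kappa_0\big).
\end{equation}
As long as $u$ is bounded, the right hand side is $O(u)$ and is a Lipschitz function of $(u,\nabla u)$.
We extend it by $0$ for $u\le0$.

Let $G_\Omega\sim r^{2-2n}$ be the Dirichlet Green function with pole $x$.
Then $U(G_\Omega^{-1/(n-1)})$ is a supersolution of \eqref{eq:u}.
For a subsolution take a small $r_0>0$ and put $y=r/r_0$ and $\tilde f=r^2(1-y)^{-2}$ for $y<1$.
This function has
$$
Q=(1-y)^{-4},\qquad nQ-\Box\tilde f=\tfrac12Q\big((2n-3)y+O(r^2)\big)\ge(n-2)yQ .
$$
Moreover $\tilde f^{1/2}\le yQ$, and $Q>K$ implies $y>\frac34$.
Hence $\Box\tilde f\le nQ-\kappa$, and $U(\tilde f)$, extended by $0$, is a subsolution.
It lies below the supersolution because $\tilde f^{1-n}$ is subharmonic.

We apply the method of sub- and supersolutions \cite{AC} on $\Omega\setminus B(x,\delta)$ and let $\delta\to0$.
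This yields a $C^2$-solution $u$ between the two barriers.
It is positive by the strong maximum principle.
Gradient estimates for \eqref{eq:u} on rescaled annuli show that $Q\to1$ at $x$.
So $\kappa=0$ near $x$ and $f^{1-n}$ is a fundamental solution there.
Let $B$ be the trace-free part of $\nabla^2f$.
Then near $x$
\begin{equation}\label{eq:pole}
f=r^2(1+O(r)),\qquad Q=1+O(r),\qquad B=O(r).
\end{equation}
These asymptotics are not uniform, but they only enter through limits.

\smallskip
\emph{Step 2. A priori bounds.}
For $t>0$ put
$$
G_t=\frac1n\int_{\min(f,t)}^t(s^{-n}-t^{-n})\,ds,\qquad m_t=\Big(t^{-n}Q+\frac\kappa n(f^{-n}-t^{-n})\Big)1_{\{f<t\}} .
$$
For $\tau<t$ the function $G_t-G_\tau\ge0$ is $C^{1,1}$ with compact support in $\Omega$, and \eqref{eq:f} gives
\begin{equation}\label{eq:mt}
m_t-m_\tau=\Box(G_t-G_\tau).
\end{equation}
By \eqref{eq:pole}, $\int m_t=1$ for all $t$.
Consider the measure $\mu=(Q+\kappa)f^{-n}\omega^n$ and the shells $S_t=\{t/4\le f\le t/2\}$.
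On $S_t$ we have $\mu\le Cm_t\,\omega^n$, so $\mu(S_t)\le C$.
Since $Q+\kappa\ge\sqrt f$, it follows that
$$
\int(G_t+|\nabla G_t|)\le C\int_{\{f<t\}}(f^{1/2}+f^{1/4})\,d\mu\le C(t^{1/2}+t^{1/4}).
$$
The mean values of $\psi$ over small balls about $x$ converge to $\psi(x)$.
Hence $\int w\,m_\tau\to0$ as $\tau\to0$.
We test \eqref{eq:ell}, $\Delta w\le\div Y+C$ and $\Delta r=\div Y$ with $G_t-G_\tau$ and let $\tau\to0$.
The result is
$$
\int_{S_t}(w+r)\,d\mu+\int_{S_t}|\nabla\ell|^2f^{1-n}\le C(t^{1/2}+t^{1/4}).
$$
Put $\eps=\min(1,f^{1/8})$.
Summation over dyadic shells gives
\begin{equation}\label{eq:apriori}
\begin{gathered}
\int\xi\,\big(\eps+w+r+(1+w)(f+\sqrt f)\big)\,d\mu\le C,\\
\int\eps^{-1}\xi f^{1-n}(1+|\nabla\ell|^2)\le C .
\end{gathered}
\end{equation}
Since $|\nabla u|^2=4\xi f^{1-n}Q$, and in view of \eqref{eq:u}, we have in particular
\begin{equation}\label{eq:apriori2}
\int\Big(w(\Delta u)^2+(1+w)|\nabla u|^2+\beta^2\kappa_0(Q+\kappa)\Big)\le C .
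\end{equation}

\smallskip
\emph{Step 3. Bochner's formula.}
Put $\Lambda=2Q-\frac14(Q-2K)_+$ and
$$
X=\nabla^2u(\nabla u)-\Delta u\,\nabla u+(n+s_1)\beta^2\Lambda\,\nabla f .
$$
Write $B_0=B(\nabla f,\nabla f)/4f$, so that $|B_0|\le Q|B|$.
We have
\begin{gather*}
\nabla^2u=-\beta\Big(B+2\big(Q-\tfrac\kappa n\big)g-\tfrac{n+s_1}{2f}\,df\otimes df\Big),\\
f\nabla Q=\tfrac12B(\nabla f)-\tfrac\kappa n\nabla f,\qquad\div(f^{-n}\nabla f)=-4\kappa f^{-n}.
\end{gather*}
By Bochner's formula, the first two terms of $X$ have divergence $\Ric(\nabla u,\nabla u)$ plus
$$
|\nabla^2u|^2-(\Delta u)^2=\beta^2\Big(|B|^2+8(2n-1)\big(Q-\tfrac\kappa n\big)(\kappa+s_1Q)-4(n+s_1)B_0\Big).
$$
Adding the third term we get $\div X=\Ric(\nabla u,\nabla u)+\beta^2\mathcal R$ in the weak sense, where
\begin{align*}
\mathcal R={}&|B|^2+8\big((n-1)s_1-s_2\big)Q^2+8\kappa\big((n-2-3s_1)Q-(2-\tfrac1n)\kappa\big)\\
&+1_{\{Q>2K\}}\Big((n+s_1)\big(\kappa(Q-2K)+\tfrac{\kappa Q}n-\tfrac12B_0\big)+(ns_1+s_2)Q(Q-2K)\Big).
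\end{align*}
Suppose first that $\kappa=\kappa_1$.
Then the third summand is at least $8\kappa_1(nK-8Q)$.
For $Q\le2K$ this is at least $\kappa_1Q$.
For $Q>2K$ we have $\kappa_1\ge\frac{n-2}4Q$, and the last two summands together are at least
$$
(n-64)\kappa_1Q-\tfrac12|B|^2-\tfrac18(n+2)^2Q^2\ge\kappa_1Q-\tfrac12|B|^2 ,
$$
because $n\ge200$.
Hence in general
$$
\beta^2\mathcal R\ge\beta^2\big(\tfrac12|B|^2+\kappa_1Q\big)+\varpi\,Q^2f^{-n}-C\beta^2\kappa_0(Q+\kappa),
$$
where
$$
\varpi=8\xi\,\big((n-1)s_1-s_2\big)=\frac{16(n-1)}{1+f^2}-\frac{32f^2}{(1+f^2)^2}>0 .
$$

Let $\chi=\min(1,(2-r)_+)$, let $\tau>0$ be very small, and put
$$
I=\int_{\{f>\tau\}}\chi^2\gamma\beta^2\big(\tfrac12|B|^2+\kappa_1Q\big).
$$
We integrate $\chi^2\gamma\div X$ over $\{f>\tau\}$.
On $\{f=\tau\}$ the outward normal component of $X$ is $(2(n-1)\xi+O(1))f^{-n}|\nabla f|$ by \eqref{eq:pole}, and the $O(1)$-term tends to $-4$.
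The flux of $f^{-n}\nabla f$ through this sphere is $4n$.
As $\gamma\le1$, the boundary term is at most $16n(n-1)\log\frac1\tau+C$.

To the Ricci term we apply Lemma~\ref{lem:ricci}, after replacing $U$ on $[0,\tau]$ by its tangent line at $\tau$.
The set $\{f<\tau\}$ contributes $O(\xi(\tau)\tau^{1/4})$ to each integral there.
We have $|\nabla^2u|\le C\beta N$ and $|X|\le C\beta N|\nabla u|$ with
$$
N=|B|+\sqrt{\kappa_1Q}+\kappa_0+Q\,1_{\{Q\le2K\}} .
$$
Using \eqref{eq:apriori2} we obtain
\begin{multline*}
I+\int_{\{f>\tau\}}\chi^2\gamma\,\varpi\,Q^2f^{-n}\le16n(n-1)\log\frac1\tau+\frac Ca\\
+C\int_{\{f>\tau\}}\chi\gamma\,(1+a\chi|\nabla\ell|)\,|\nabla u|\,\beta N .
\end{multline*}
In the last integral we apply Young's inequality to each summand of $N$, with weight $\eps$ for the fourth one.
By \eqref{eq:apriori} and \eqref{eq:apriori2} the last term is then at most
$$
\tfrac14I+C+Ca^2\int\gamma\,|\nabla\ell|^2\eta^2,\qquad\eta=\chi\sqrt{\xi f^{1-n}}\,\big(\sqrt Q-\sqrt{2K}\big)_+ .
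$$
The function $\eta$ vanishes near $x$, and the formula for $\nabla Q$ gives
$$
|\nabla\eta|^2+\eta^2\le C\chi^2\beta^2(|B|^2+\kappa_1Q+\kappa_0^2)1_{\{Q>2K\}}+C|\nabla u|^2 .
$$
By \eqref{eq:hardy}, $\int\gamma|\nabla\ell|^2\eta^2\le C(I+1)$.
We fix $a$ small in terms of $n$ and conclude
$$
\tfrac12I+\int_{\{f>\tau\}}\chi^2\gamma\,\varpi\,Q^2f^{-n}\le16n(n-1)\log\frac1\tau+C .
$$
Now we use $\kappa_1Q\ge K\kappa_1$ and $Q^2\ge Q\min(Q,K)$.
After this the weight $\chi^2\gamma$ can be removed by \eqref{eq:apriori}, because $1-\chi^2\gamma\le w+r$.
Since $\varpi=16(n-1)+O(f^2)$, we arrive at
\begin{equation}\label{eq:colding}
\int_{\{\tau<f<1\}}\Big(Q\min(Q,K)+\frac n{n-1}\,\xi\kappa_1\Big)f^{-n}\le n\log\frac1\tau+C .
\end{equation}

\smallskip
\emph{Step 4. Comparison with Euclidean space.}
The flux of $f^{-n}\nabla f$ through $\{f=t\}$ is $4n-4\int_{\{f<t\}}\kappa f^{-n}$.
The coarea formula and $\log\frac1f\le\frac12\xi$ give
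\begin{equation}\label{eq:flux}
\int_{\{\tau<f<1\}}\big(Q+\tfrac12\xi\kappa\big)f^{-n}\ge n\log\frac1\tau .
\end{equation}
Put $L=(2-\frac1n)Q-(1-\frac1n)Q\min(Q,K)$.
Then $L\le2Q$, and $L\le Q^{1/n}$ by convexity of $Q^{1/n-1}$.
From \eqref{eq:colding} and \eqref{eq:flux} we get
\begin{equation}\label{eq:L}
\int_{\{\tau<f<1\}}(L+\xi\kappa_0)f^{-n}\ge n\log\frac1\tau-C .
\end{equation}
On $\{f<t\}$ we have $\partial_tG_t=t^{-n-1}(t-f)$ and $t^nm_t\ge Q+\kappa(1-f/t)$.
At a point with $f<1$ consider
$$
\mathcal D=n(n+1)f^n\int_f^1\partial_tG_t\;m_t^{1/n}\,dt .
$$
Always $\mathcal D\ge(1-Cf)_+Q^{1/n}\ge L-CfQ$.
If $\kappa_0>0$, then $Q+\kappa_0=\sqrt f$.
If in addition $f$ is small in terms of $n$, this gives $\mathcal D\ge C^{-1}f^{1/2n}\ge(2+\xi)\sqrt f\ge L+\xi\kappa_0$.
In all cases $\mathcal D\ge L+\xi\kappa_0-Cf(Q+\kappa)$.
By \eqref{eq:L} and Fubini's theorem,
\begin{equation}\label{eq:gain}
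\int_\tau^1\!\int\partial_tG_t\;m_t^{1/n}\,dt\ge\frac1{n+1}\log\frac1\tau-C .
\end{equation}

\smallskip
\emph{Step 5. Conclusion.}
We return to the original metric.
Put $\mu_t=m_t(\lambda^2\omega)^n$ and let $\iota$ be as in \eqref{eq:psi} with $\iota(0)=x$.
By \eqref{eq:pole} there are $c=1-O(\sqrt\tau)$ and $s=(1+O(\sqrt\tau))\sqrt\tau/\lambda$ such that $c\mu_\tau\le\sigma_{\iota,s}$.
By \eqref{eq:mt}, Lemma~\ref{lem:diffuse} gives for $t<t'$
$$
\Psi(c\mu_{t'})\ge\Psi(c\mu_t)+nc\int(G_{t'}-G_t)\big((cm_{t'})^{1/n}-\lambda^{-2}\big)(\lambda^2\omega)^n .
$$
We sum over finer and finer partitions of $[\tau,1]$.
Then we use Fatou's lemma, \eqref{eq:gain}, the bound for $\int G_1$ from Step~2, and $\Psi(c\mu_1)\le0$.
This yields
$$
\Psi(\sigma_{\iota,s})\le\Psi(c\mu_\tau)\le c^{1+1/n}\frac n{n+1}\log\tau+C .
$$
Letting $\tau\to0$ in \eqref{eq:psi} we get $\psi(x)\le2n\log\lambda+C$.
\end{proof}

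\section{Proof of stochastic completeness}\label{sec:proof}

By \eqref{eq:bounded} we may subtract a constant and assume $\psi\le0$.
Suppose that $M$ is stochastically incomplete.
We first choose $h$ so that $w=h-\psi$ is strongly superharmonic near its infimum.
Then we derive a contradiction from Lemma~\ref{lem:ricci}.

Let $\Omega_k$ be a smooth exhaustion of $M$ and solve $\Delta v_k=v_k$ in $\Omega_k$ with boundary values $1$.
The $v_k$ decrease to a solution $v$ on $M$, and $0<v<1$ by stochastic incompleteness.
Put $z=1-v$.
Then $\Delta z=-v<0$.

Let $\nu_k$ be the harmonic measure of $\Delta-1$ on $\partial\Omega_k$ with base point $o$.
It has mass $v_k(o)\in[v(o),1]$, and $\int z\,d\nu_k=v_k(o)-v(o)\to0$.
Since $C-\psi$ is a supersolution of $\Delta-1$, we have $-\int\psi\,d\nu_k\le C-\psi(o)$.
Hence for all $A>0$ and $0<\alpha<1$
$$
\inf_M\,(Az^\alpha-\psi)\le A_0:=\frac{C-\psi(o)}{v(o)} .
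$$
Let $\eps>0$ be a small constant, to be fixed in terms of $n$, and let $A$ be large.
In Section~\ref{sec:ineq} we take
$$
a=\eps,\qquad h=Az^{\eps/A}-\inf_M\,(Az^{\eps/A}-\psi),\qquad Y=0 .
$$
Then $\inf w=0$, $|\nabla h|\le\eps|\nabla\log z|$ and $\Delta w\le C-\eps(1-z)z^{-1/2}$.
Where $w\le1$ we have $z\le z^{\eps/A}\le(1+A_0)/A$.
So there is a constant $N$ with $N\to\infty$ as $A\to\infty$ such that our upper bound for $\Delta w$ is at most $-N$ on $\{w\le1\}$.
Therefore $\theta_0=(\eps-w)_+^2$ satisfies
\begin{equation}\label{eq:theta}
\Delta\theta_0\ge2|\nabla w|^21_{\{w<\eps\}}+2N\theta_0 .
\end{equation}
We will show that $N$ is bounded independently of $A$.

Since $z$ is positive and superharmonic, $\int|\nabla\log z|^2\eta^2\le4\int|\nabla\eta|^2$ for compactly supported $\eta$.
Together with \eqref{eq:hardy} this gives
\begin{equation}\label{eq:hardy2}
\int\gamma\,\big(|\nabla h|^2+\eps^2|\nabla\ell|^2\big)\eta^2\le C\eps^2\int\gamma\,(|\nabla\eta|^2+\eta^2).
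\end{equation}

Put $\theta=\int_w^\infty2(\eps-s)_+(1+s)^\eps ds$, so that $\gamma\nabla\theta=\nabla\theta_0$ and $\theta_0\le\theta\le2\theta_0$.
Put $\zeta=e^{-d(o,\cdot)}$.
The bounded function $\zeta\theta\ge0$ tends to $0$ at infinity.
It is positive on a set of positive measure because $\inf w=0$ and $\psi$ is quasi-psh.
Hence $\int\zeta\theta u^2$ attains a positive maximum on the unit sphere of $W^{1,2}(M)$.
This provides $\lambda>0$ and a positive function $u\in W^{1,2}(M)$ with
$$
\Delta u=(1-V)u,\qquad V=\lambda\zeta\theta,\qquad\int u^2=1 .
$$
It lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$.
Put $e=\int Vu^2=1+\int|\nabla u|^2$.

We pair the identity $\Delta(u^2)=2(|\nabla u|^2+u^2-Vu^2)$ with $\min(w,k)$, whose Laplacian is at most $C$.
The cut-off errors vanish in the limit because $u\nabla\ell\in L^2$ by \eqref{eq:ell}.
Since $wV\le\eps V$, we obtain for $k\to\infty$
\begin{equation}\label{eq:wu}
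\int w\,(u^2+|\nabla u|^2)\le Ce .
\end{equation}

Put $H=|\nabla^2\log u|$ and $Q=|\nabla\log u|^2$.
From $\Delta\log u=1-V-Q$ we get $V+Q\le C(1+H)$ and $|\nabla^2u|\le Cu(1+H)$.
Bochner's formula reads
\begin{equation}\label{eq:bochner}
\tfrac12\div(u^2\nabla Q)=u^2H^2+\Ric(\nabla u,\nabla u)-u\langle\nabla u,\nabla V\rangle .
\end{equation}
Let $\chi=\chi_R$ with $R\ge1$ and put $I=\int\chi^2\gamma u^2H^2$.
As $\gamma\ge\frac12$ where $V>0$,
$$
\int\chi^2V^2u^2+\int\chi^2\gamma|\nabla^2u|^2\le C(I+1).
$$
We multiply \eqref{eq:bochner} by $\chi^2\gamma$, integrate, and estimate the terms one by one.
Constants $C_\eps$ depend only on $n$ and $\eps$.
By \eqref{eq:hardy2} with $\eta=\chi|\nabla u|$, the left hand side contributes at most
$$
\int\gamma\,(2\chi+\eps\chi^2|\nabla\ell|)\,|\nabla u|\,uH\le C\eps I+C_\eps e .
$$
By Lemma~\ref{lem:ricci}, \eqref{eq:hardy2}, \eqref{eq:wu} and $w(\Delta u)^2\le(\eps V^2+w)u^2$,
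$$
-\int\chi^2\gamma\,\Ric(\nabla u,\nabla u)\le C\eps I+C_\eps e .
$$
Finally, $|\nabla\zeta|\le\zeta$ and $|\nabla\theta_0|=2\sqrt{\theta_0}\,|\nabla w|$.
Thus \eqref{eq:theta} gives
\begin{align*}
\int\chi^2\gamma\,u\langle\nabla u,\nabla V\rangle&\le\frac\lambda2\int\chi^2\zeta\,\langle\nabla(u^2),\nabla\theta_0\rangle+\int\chi^2Vu|\nabla u|\\
&\le\frac\lambda2\int\zeta u^2\,(5-2N\chi^2)\,\theta_0+\int\chi^2Vu|\nabla u|\\
&\le-\frac N2\int\chi^2Vu^2+\eps I+C_\eps e .
\end{align*}
Altogether,
$$
I+\frac N2\int\chi^2Vu^2\le C\eps I+C_\eps e .
$$
We fix $\eps$ with $C\eps\le1$ and let $R\to\infty$.
Then $Ne\le2C_\eps e$, which is false for large $A$.
This contradiction proves Theorem~\ref{thm:main}.

\section{Concluding remarks}

\begin{rem}\label{rem:growth}
Unlike Yau's theorem, Theorem~\ref{thm:main} is not a consequence of the volume criterion \eqref{eq:Grig}.
On $(\C^2\setminus\{0\})\times\C$ put $s=\log(|z_1|^2+|z_2|^2)$ and $x=\operatorname{Re}z_3$.
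Consider $\omega=dd^c\Phi$ with
$$
\Phi(s,x)=F(s)+\frac{x^2}2-2\sum_{k\ge1}k^{-2}e^{-k\delta(s)}\cos kx .
$$
Here $\eps>0$ is small and $s_0$ is large.
The function $F$ satisfies $F',F''>0$, equals $1/\log|s|$ for $s\le-s_0$, and equals $e^s$ plus a constant for large $s$.
The function $\delta$ equals $|s|^{-\eps}$ for $s\le-2s_0$ and is constant for $s\ge-s_0$, with $\delta^{(j)}=O(|s|^{-\eps-j})$ in between.

We have $\Phi_{xx}=\sinh\delta/(\cosh\delta-\cos x)$.
For $s\le-s_0$ the quantities $(\Phi_s-F')/s$, $\Phi_{ss}-F''$ and $\Phi_{sx}^2/\Phi_{xx}$ are $O(|s|^{-2-\eps}\log|s|)$.
This is negligible compared with $F''\sim(s\log|s|)^{-2}$.
So the Hessian of $\Phi$ is comparable to $\operatorname{diag}(F'',\Phi_{xx})$, and $\omega$ is a complete K\"ahler metric.
Its Ricci form is $2\,dd^cs-dd^c\log(\Phi_s\det\nabla^2\Phi)$.
Each derivative $s\partial_s$ or $\partial_x$ costs at most a fixed power of $1/\delta$, so
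$$
\tfrac14\scal=\frac2{\Phi_s}+O(|s|^{C\eps})\to+\infty\qquad\text{as }s\to-\infty .
$$
Hence the scalar curvature is bounded from below.

Reaching level $s\ll0$ from level $0$ takes distance $O(\log\log|s|)$.
At that level one period in $x$ has length $O(\sqrt\delta\log\frac1\delta)$.
So a ball of radius $O(\log\log|s|)$ contains $|s|^{\eps/3}$ periods at level $0$.
Therefore $\log V(o,r)\ge e^{cr}$ for some $c>0$ and all large $r$.
\end{rem}

\begin{rem}
The function $\psi$ also limits the positive part of the scalar curvature.
Let $M$ be as in Theorem~\ref{thm:main}.
After the reductions of Section~\ref{sec:bound} we have $\Delta\psi\ge\scal-C$ and $\psi\le C$.
Comparison with the Dirichlet heat kernels of an exhaustion gives
$$
\int_0^t\!\int_Mp(s,o,y)\,\scal(y)\,dy\,ds\le C'(1+t)\qquad\text{for all }t>0 ,
$$
with a constant $C'$ depending on $M$ and $o$.
By Theorem~\ref{thm:main}, $p(s,o,\cdot)$ is a probability density.
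As $s\to\infty$ it converges locally to the reciprocal of the volume of $M$.
Hence the scalar curvature is integrable if the volume is finite, and it cannot tend to $+\infty$ at infinity if the volume is infinite.
\end{rem}

\begin{rem}
By Example~\ref{ex:herm}, ``K\"ahler'' cannot be replaced by ``Hermitian'' in Theorem~\ref{thm:main}.
Nor is a bound $\scal\ge-C(1+r)^{2+\eps}$ sufficient, as the surfaces with metric $dr^2+\exp(2r^\alpha)\,d\theta^2$ near infinity, $\alpha>2$, show.
We do not know whether $\scal\ge-C(1+r)^2$ suffices on all complete K\"ahler manifolds.
\end{rem}

\end{document}
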